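\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper, hmargin={3cm,3cm}, centering]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\nnorm}[1]{\lvert\!|\!| #1|\!|\!\rvert}

\begin{document}

\title[Multiple averages along nil-equidistributed sequences]{Multiple ergodic averages along nil-equidistributed sequences and applications to random differences}
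\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if a sequence of integers $(a(n))_n$ equidistributes along the orbits of $\ell$-step nilsystems, then in every measure preserving system the averages of $T^{a(n)}f_1\cdots T^{\ell a(n)}f_\ell$ converge in the mean, to the same limit as for $a(n)=n$. No growth, smoothness or seminorm assumption is needed. This characterizes the sequences that reproduce all the Furstenberg averages. It also proves the conjecture of Frantzikinakis, Lesigne and Wierdl that Szemer\'edi's theorem holds almost surely with differences in a random set containing $n$ with probability $\sigma_n$, for $\sigma_n$ non-increasing and $n\sigma_n\to\infty$.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X,\cX,\mu,T)$ be a \emph{system}, that is, a standard probability space with an invertible measure preserving transformation. For a sequence of integers $(a(n))_n$ and $f_1,\ldots,f_\ell\in L^\infty(\mu)$, consider the averages
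\begin{equation}\label{E:av}
\frac1N\sum_{n=1}^N T^{a(n)}f_1\cdot T^{2a(n)}f_2\cdot\ldots\cdot T^{\ell a(n)}f_\ell .
\end{equation}
For $a(n)=n$ they underlie Furstenberg's proof of Szemer\'edi's theorem \cite{Fu}, and they converge in $L^2(\mu)$ by Host and Kra \cite{HK} and Ziegler \cite{Z}. We ask which other sequences give the same limit in every system.

Frantzikinakis \cite{F1} showed that many Hardy sequences do. Among them is $[q(n)]$, for any real polynomial $q$ not of the form $c\tilde q+d$ with $c,d\in\R$ and $\tilde q\in\Q[t]$. Karageorgos and Koutsogiannis \cite{KK} obtained the same result along the primes, and identified the limit for strongly independent families of polynomials. The underlying method has two steps. Repeated van der Corput differencing reduces the problem to nilsystems, and an equidistribution theorem then computes the limit.

The first step needs a sequence that resembles a polynomial, and this has limited the whole theory. Frantzikinakis \cite{F3} proposed that it should be enough to test nilsystems. Frantzikinakis and Kuca \cite{FK} proved a criterion of this kind for sequences that are already known to satisfy seminorm estimates. We refer to \cite{Ku} for a survey.

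The gap is widest for random sequences, where $n$ is selected with probability $\sigma_n$. Single averages converge in the mean when $n\sigma_n\to\infty$ (see \cite{Bo}). Frantzikinakis, Lesigne and Wierdl \cite{FLW1,FLW2} conjectured that this condition also suffices for multiple recurrence and convergence. The published results for progressions of length $k\ge3$ \cite{Ch,FLW1,FLW2,BG,BC} all require a power of $N$ many differences in $[1,N]$. For odd $k$, for instance, the bound in \cite{BC} is $N^{1-2/k}$ up to logarithms.

In this paper we show that the first step is never needed: equidistribution in nilsystems determines the limit of \eqref{E:av} (Theorem~\ref{T:main}). The conjecture on random differences follows (Corollary~\ref{C:rand}).

Our starting point is the recent solution of Rokhlin's multiple mixing problem \cite{O}. From it we take the ordered arrays of limits, their saturation (a method of Austin \cite{A}), the rectangle identities that produce lines of unimodular functions, and the use of dissociated sets against zero entropy. Proposition~\ref{P:sq} follows the outline given in the introduction of \cite{O}, and Lemmas~\ref{L:sat} and~\ref{L:sq} adapt its Section~3. The results of \cite{O} do not apply here, because our systems are not mixing and independence holds only over the distal factor. We therefore prove all that we use.

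Over such a base, time need not act on the unimodular functions by a single automorphism. It can drift through a higher rank group, as in $n\mapsto b_1^{[n\beta_1]}b_2^{[n\beta_2]}$. The main new ingredient, Proposition~\ref{P:bundle}, controls this drift. A unique ergodicity argument in the style of Furstenberg then passes from the distal factor to the nilfactor.

\subsection*{Notation} We write $\N=\{1,2,\ldots\}$, $Tf=f\circ T$ and $e(t)=e^{2\pi it}$. The integer part is $[\cdot]$ and the upper density is $\bar d$. Inner products are linear in the first variable. Spans in Hilbert spaces are closed.

\section{Main results}

\begin{definition*}
A sequence of integers $(a(n))_n$ is \emph{good for $\ell$-step equidistribution} if for every $\ell$-step nilmanifold $G/\Gamma$, every $b\in G$, $x\in G/\Gamma$ and $F\in C(G/\Gamma)$,
\[
\lim_{N\to\infty}\frac1N\sum_{n=1}^NF(b^{a(n)}x)=\lim_{N\to\infty}\frac1N\sum_{n=1}^NF(b^{n}x).
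\]
It is \emph{nil-equidistributed} if this holds for all $\ell$.
\end{definition*}

\begin{theorem}\label{T:main}
Let $\ell\in\N$ and let $(a(n))_n$ be good for $\ell$-step equidistribution. Then for every system and all $f_1,\ldots,f_\ell\in L^\infty(\mu)$ we have, in $L^2(\mu)$,
\begin{equation}\label{E:main}
\lim_{N\to\infty}\frac1N\sum_{n=1}^N T^{a(n)}f_1\cdot\ldots\cdot T^{\ell a(n)}f_\ell=\lim_{N\to\infty}\frac1N\sum_{n=1}^N T^{n}f_1\cdot\ldots\cdot T^{\ell n}f_\ell .
\end{equation}
\end{theorem}

Every sequence $F(b^nx)$ as above is a uniform limit of linear combinations of sequences $\int\prod_{j=0}^{\ell}T^{jn}f_j\,d\mu$, for a suitable $\ell$ \cite[Proposition~2.4]{F2}. So we get a characterization.

\begin{corollary}\label{C:iff}
A sequence satisfies \eqref{E:main} for all $\ell$, all systems and all bounded functions if and only if it is nil-equidistributed.
\end{corollary}

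Furstenberg's multiple recurrence theorem and correspondence principle \cite{Fu} give the following consequence of Theorem~\ref{T:main}.

\begin{corollary}\label{C:sz}
Let $(a(n))_n$ be good for $\ell$-step equidistribution and let $E\subseteq\N$ have $\bar d(E)>0$. Then
\[
\liminf_{N\to\infty}\frac1N\sum_{n=1}^N\bar d\big(E\cap(E-a(n))\cap\ldots\cap(E-\ell a(n))\big)>0 .
\]
\end{corollary}

\subsection{Random sequences and primes}
Let $(\sigma_n)_n$ be a non-increasing sequence in $[0,1]$ with $n\sigma_n\to\infty$. Select each $n\in\N$ independently with probability $\sigma_n$, and let $r_1<r_2<\cdots$ be the selected integers.

\begin{theorem}\label{T:rand}
Let $(b(n))_n$ be nil-equidistributed and of polynomial growth. Then, almost surely, $a(n)=b(r_n)$ satisfies \eqref{E:main} simultaneously for all $\ell$, all systems and all bounded functions.
\end{theorem}

We may take $b(n)=n$. By \cite{F1,KK} and Corollary~\ref{C:iff}, we may also take $[q(n)]$ or $[q(p_n)]$, where $q$ is as in the introduction and $p_n$ is the $n$-th prime. The first choice gives:

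\begin{corollary}\label{C:rand}
Almost surely, every $E\subseteq\N$ with $\bar d(E)>0$ contains arbitrarily long arithmetic progressions with common difference in $\{r_n:n\in\N\}$.
\end{corollary}

For $\sigma_n\sim(\log\log n)/n$ we have $\log r_n\sim n/\log n$, so these sequences can grow almost exponentially. The condition on $\sigma_n$ in Theorem~\ref{T:rand} is sharp: if $n\sigma_n$ is bounded, the random set is almost surely a Sidon set \cite{KaK}, and \eqref{E:main} fails for $\ell=1$.

\subsection{Several sequences}
The core of the paper is a statement about arbitrary configurations.

\begin{definition*}
Let $I$ be a finite set with $|I|\ge2$. A sequence $(\nu_N)_N$ of probability measures on $\Z^I$ is \emph{pairwise ergodic} if there is $Q\in\N$ such that
\[
\lim_{N\to\infty}\int e\big((m_j-m_{j'})\theta\big)\,d\nu_N(m)=0\qquad\text{for all } j\neq j' \text{ and } \theta\notin Q^{-1}\Z .
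\]
\end{definition*}

\begin{theorem}\label{T:distal}
Let $(\nu_N)_N$ be pairwise ergodic, let $(X,\cX,\mu,T)$ be ergodic with largest distal factor $\cD$, and let $f_j\in L^\infty(\mu)$, $j\in I$. If $\E(f_s|\cD)=0$ for some $s\in I$, then
\[
\lim_{N\to\infty}\int\Big|\int\prod_{j\in I}T^{m_j}f_j\,d\mu\Big|\,d\nu_N(m)=0 .
\]
\end{theorem}

Our proofs give no rates, so they do not yield a finitary threshold for random differences. We do not treat commuting transformations. For explicit sequences of superpolynomial growth, such as $[n^{\log\log n}]$, Theorem~\ref{T:main} reduces the problem to equidistribution on nilmanifolds, which we do not prove here.

\section{Background Material}

\subsection{Nilfactors}
Let $X$ be ergodic. The Host--Kra seminorms satisfy
\[
\nnorm{f}_{k+1}^{2^{k+1}}=\lim_{N\to\infty}\frac1N\sum_{n=1}^N\nnorm{\bar f\cdot T^nf}_k^{2^k}.
\]
We have $\nnorm f_{k+1}=0$ exactly when $\E(f|\cZ_k)=0$, and the factor $\cZ_k$ is an inverse limit of $k$-step nilsystems. The right side $A(f_1,\ldots,f_\ell)$ of \eqref{E:main} exists, and if $|f_j|\le1$ for all $j$, then
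\begin{equation}\label{E:HK}
\|A(f_1,\ldots,f_\ell)\|_2\le C_\ell\min_j\nnorm{f_j}_\ell .
\end{equation}
All of this is in \cite{HK}.

\subsection{Distal and Pinsker factors}
We use the following standard facts about an ergodic system $X$ (see \cite{Fu,G}).
\begin{enumerate}[(B1)]
\item The factor $\cD$ contains all eigenfunctions. It is reached from $\cZ_k$ by a transfinite tower of isometric extensions and inverse limits. The extension $X\to\cD$ is relatively weakly mixing. The system $X\times_\cD X$ is ergodic, and its largest distal factor is again $\cD$.
\item Let $\cY'\to\cY$ be an isometric extension of ergodic systems. Then $L^2(\cY')\ominus L^2(\cY)$ is spanned over $L^\infty(\cY)$ by the entries of bounded vector functions $\varphi$ such that $\E(\varphi|\cY)=0$, $\E(\varphi\varphi^*|\cY)=\mathrm{Id}$ and $T\varphi=\Lambda\varphi$, with $\Lambda$ a $\cY$-measurable unitary matrix.
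\item Weakly mixing and compact extensions are relatively disjoint. We use this as follows. Let $X$ and $\cW\supseteq\cD$ be factors of a system, not necessarily ergodic, with $\E(g|\cW)=\E(g|\cD)$ for all $g\in L^\infty(\cX)$. Then the same identity holds for every compact extension of $\cW$ in that system.
\item The Pinsker factor $\Pi$ contains $\cD$ and has zero entropy. There is a $\sigma$-algebra $\mathcal F$ with $T^n\mathcal F\uparrow\cX$ and $T^{-n}\mathcal F\downarrow\Pi$. Countable joinings of zero entropy systems have zero entropy.
\end{enumerate}

\subsection{Probability and measurability}
A sequence of random variables is \emph{spreadable} if all its subsequences have the same law. By Ryll-Nardzewski's theorem it is then conditionally i.i.d.\ \cite[Theorem~1.1]{Ka}. We use without comment that analytic sets are measurable and that analytic sets with countable sections admit measurable enumerations.

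\section{Independence Results}

All random variables in this section take values in standard Borel spaces. A \emph{triple} consists of three pairwise independent random variables $\xi_0,\xi_1,\xi_2$.

Suppose that $g(\xi_1)=\zeta(\xi_0)h(\xi_2)$ almost surely, where all three functions have modulus one. We then call $g$ a \emph{label} at $\xi_1$, and $h$ its \emph{partner} at $\xi_2$. Labels that differ by a constant factor are identified. The \emph{active space} at $\xi_1$ is the closure in $L^2(\xi_1)$ of the functions $\E(F(\xi_0,\xi_2)|\xi_1)$. It contains the labels. The same definitions apply to any ordering of the triple.

\begin{lemma}\label{L:lab}
The labels at $\xi_1$ form a countable abelian group, and distinct labels are orthogonal. The maps $g\mapsto h$ and $g\mapsto\zeta$ are isomorphisms onto the label groups at $\xi_2$ and $\xi_0$.
\end{lemma}

\begin{proof}
Pairwise independence gives $\E g=\E\zeta\,\E h$, $\E h=\E\bar\zeta\,\E g$ and $\E\zeta=\E g\,\E\bar h$. So either all three means vanish, or all have modulus one and the three functions are constant. Apply this to quotients of labels.
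\end{proof}

\begin{definition*}
An array $(Y_{ab})_{a,b\in\{0,1,2\}}$ of random variables is a \emph{square} if:
\begin{enumerate}[(S1)]
\item any two rows are independent, and any two columns are independent;
\item for $a\ne a'$ and $J\subsetneq\{0,1,2\}$, row $a$ is conditionally independent, given $(Y_{ab})_{b\in J}$, of row $a'$ together with the columns in $J$.
\end{enumerate}
\end{definition*}

Each row and each column of a square is a triple. Permuting rows or columns gives another square.

\begin{proposition}\label{P:sq}
Let $Y_{ab}$ be an entry of a square, and let $V^r$ and $V^c$ be the active spaces of its row and its column at this entry.
\begin{enumerate}[\rm(i)]
\item An element of $V^r$ that is orthogonal to all row labels is orthogonal to $V^c$.
\item If $V^r$ and $V^c$ are spanned by labels, then every row label is either a column label or orthogonal to $V^c$.
\item Let $g$ be both a row label and a column label, and let $a'\ne a$, $b'\ne b$. Then its row partner at $Y_{ab'}$ is a column label, its column partner at $Y_{a'b}$ is a row label, and these two have the same partner at $Y_{a'b'}$.
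\end{enumerate}
\end{proposition}

\begin{proof}
For $a,b\in\{1,2\}$ put $H_{ab}=L^2(Y_{ab})$. Define random contractions $R_a\colon H_{a1}\to H_{a2}$ and $C_b\colon H_{1b}\to H_{2b}$ by
\[
\langle R_ag,h\rangle=\E(g\bar h\,|\,Y_{a0}),\qquad \langle C_bg,h\rangle=\E(g\bar h\,|\,Y_{0b}).
\]
By (S1), any three of $Y_{10},Y_{20},Y_{01},Y_{02}$ are independent. By (S2), row $0$ and column $0$ are conditionally independent given $Y_{00}$.

\smallskip\noindent\emph{Step 1: two identities.}
Let $\mathcal C$ be generated by row $0$ and column $0$, and let $a,b\in\{1,2\}$. We make three observations.
\begin{itemize}
\item By (S2) with $J=\{0\}$, the law of row $a$ given $\mathcal C$ is its law given $Y_{a0}$.
\item By (S2) for row $0$ with $J=\{0,b\}$, together with (S1), the law of column $b$ given $\mathcal C$ is its law given $Y_{0b}$.
\item By (S2) for row $a$ with $J=\{0,b\}$, the two neighbours of $Y_{ab}$ in the block $\{1,2\}^2$ are independent given $\mathcal C$ and $Y_{ab}$.
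\end{itemize}
So the correlation, given $\mathcal C$, of two opposite corners of the block can be computed through either remaining corner. Thus, almost surely,
\begin{equation}\label{E:rect}
C_2R_1=R_2C_1,\qquad C_1R_1^*=R_2^*C_2 .
\end{equation}
This pair of identities is invariant under all symmetries of the block.

\smallskip\noindent\emph{Step 2: positive parts.}
Define positive operators by $\rho_{a1}^2=\E R_a^*R_a$, $\rho_{a2}^2=\E R_aR_a^*$, $\sigma_{1b}^2=\E C_b^*C_b$ and $\sigma_{2b}^2=\E C_bC_b^*$. The active spaces at $Y_{ab}$ are $V^r_{ab}=(\ker\rho_{ab})^\perp$ and $V^c_{ab}=(\ker\sigma_{ab})^\perp$.

From \eqref{E:rect} we get $C_1R_1^*R_1=R_2^*R_2C_1$. Since $R_1,R_2,C_1$ are independent, averaging gives
\begin{equation}\label{E:int}
C_1R_1^*R_1=C_1\rho_{11}^2=\rho_{21}^2C_1 .
\end{equation}
Hence $C_1$ maps $V_{11}^r$ into $V_{21}^r$, the operators $\rho_{11}$ and $\sigma_{11}$ commute, and $R_1^*R_1=\rho_{11}^2$ on $V^c_{11}$. The symmetric statements hold at every corner.

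Put $V_{ab}=V^r_{ab}\cap V^c_{ab}$. On these spaces $R_a=\hat R_a\rho_{a1}$ and $C_b=\hat C_b\sigma_{1b}$, where $\hat R_a\colon V_{a1}\to V_{a2}$ and $\hat C_b\colon V_{1b}\to V_{2b}$ are unitary and intertwine both the $\rho$'s and the $\sigma$'s. Cancelling $\rho_{11}\sigma_{11}$, which has dense range in $V_{11}$, we obtain
\begin{equation}\label{E:unit}
\hat C_2\hat R_1=\hat R_2\hat C_1 .
\end{equation}

\smallskip\noindent\emph{Step 3: commutativity.}
We resample in two ways, and mark the new copies by primes.

First resample $(Y_{10},Y_{01})$ conditionally on $(Y_{20},Y_{02})$. Then \eqref{E:unit} gives $\hat R_1^{-1}\hat R_1'=\hat C_1^{-1}\hat C_1'$, and on each side the two factors are independent. So these two quotients of independent copies have the same law. Let $\Sigma$ be its support in the strong topology.

Next resample $(Y_{01},Y_{02})$ conditionally on column $0$. Then
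\[
\hat C_1^{-1}\hat C_1'=\hat R_1^{-1}(\hat C_2^{-1}\hat C_2')\hat R_1 .
\]
Here $\hat C_1$ and $\hat C_1'$ are independent, and $\hat R_1$ is independent of all four column operators. Comparing two values of $\hat R_1$, we see that $\hat R_1^{-1}\hat R_1'$ commutes with an independent $\hat C_1^{-1}\hat C_1'$. So $\Sigma$, $\rho_{11}$ and $\sigma_{11}$ generate an abelian von Neumann algebra $\mathcal N$ on $V_{11}$. For typical fixed values $R^\circ$ of $\hat R_1$ and $C^\circ$ of $\hat C_1$, the operators $(R^\circ)^{-1}R_1$ and $(C^\circ)^{-1}C_1$ lie in $\mathcal N$ almost surely.

\smallskip\noindent\emph{Step 4: eigenvectors.}
We claim that $\mathcal N$ is atomic. Write $\mathcal N=L^\infty(\Theta)$, so that $(R^\circ)^{-1}R_1$ is a jointly measurable function $\kappa_\vartheta(Y_{10})$, with $\kappa_\vartheta\ne0$ in $L^2(Y_{10})$. Suppose $\Theta$ has a diffuse part. By separability there are $\kappa\neq0$ and a diffuse set of positive measure on which $\|\kappa_\vartheta-\kappa\|_2\le\|\kappa\|_2/2$. Take orthonormal $g_1,\ldots,g_n$ in the corresponding spectral subspace, and put $F=\sum_l g_l\,\overline{R^\circ g_l}$. Then $\|F\|_2=\sqrt n$, because $Y_{11}$ and $Y_{12}$ are independent. But $\|\E(F|Y_{10})\|_2\ge n\|\kappa\|_2/2$. For large $n$ this is impossible.

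So $V_{11}$ has an orthonormal basis of joint eigenvectors $g$. For each of them
\begin{equation}\label{E:eig}
\hat R_1g=\zeta(Y_{10})h,\qquad \hat C_1g=\psi(Y_{01})g',
\end{equation}
with fixed unit vectors $h,g'$ and unimodular $\zeta,\psi$. By \eqref{E:unit}, the independent vectors $\hat C_2h$ and $\hat R_2g'$ span the same line, which is therefore constant. Write $\hat C_2h=\psi'(Y_{02})h'$ and $\hat R_2g'=\zeta'(Y_{20})h'$. Then $\psi\overline{\psi'}=\zeta\overline{\zeta'}$. The two sides are conditionally independent given $Y_{00}$, so both are functions of $Y_{00}$. Thus \emph{$\psi$ is a row label at $Y_{01}$}.

\smallskip\noindent\emph{Step 5: conclusions.}
For (i), we may assume that the entry is $Y_{01}$. Let $u$ be row active there and orthogonal to the row labels. We need $\E(\bar u\,g\,\bar g'')=0$ for all $g\in H_{11}$ and $g''\in H_{21}$. This is clear if $g\perp V_{11}^c$. If $g\in V_{11}$, then by Step 4 the function $\langle C_1g,g''\rangle$ lies in the span of the row labels, so it holds again. If $g\perp V^r_{11}$, apply \eqref{E:int} to the square with the rows reordered so that row $2$ is the conditioning row. Its column operator sends $u$ into $V^r_{11}$, so $\E(\bar ug\,|\,Y_{21})=0$. These three cases span $H_{11}$, because $\rho_{11}$ and $\sigma_{11}$ commute.

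For (ii), take the entry $Y_{11}$ and expand an eigenvector $g$ in row labels. The operator $R_1$ sends each label to its partner times a label at $Y_{10}$, and the latter are pairwise orthogonal. So \eqref{E:eig} forces $g$ to be a multiple of a single row label. Likewise it is a multiple of a column label. Thus $V_{11}$ is spanned by common labels. Any other row label lies in $V^r_{11}\ominus V_{11}$, which is orthogonal to $V^c_{11}$.

For (iii), take $a=b=1$ and $a'=b'=2$. We have $R_1^*h=\bar\zeta g$ and $C_1g=\psi g'$, where $h,g'$ are the partners. By \eqref{E:rect}, $R_2^*C_2h=\bar\zeta\psi g'$. Since the operators are contractions, $C_2h=\bar\zeta\psi R_2g'$ and this is a unit vector. As in Step 4, $C_2h=\psi'h'$ and $R_2g'=\zeta'h'$ for a fixed unit vector $h'$. Now $h\bar h'$ has norm one, and so does its conditional expectation $\psi'$. Hence $h\bar h'=\psi'$, and similarly $g'\bar h'=\zeta'$.
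\end{proof}

\section{Results on Bundles of Groups}

A sequence in an abelian group is \emph{dissociated} if it satisfies no non-trivial finite relation with coefficients in $\{0,\pm1\}$.

\begin{lemma}\label{L:alg}
Let a group $G$ act by automorphisms on a non-zero abelian group $\Lambda$. Let $\delta\colon G\to\Z^d$ be a surjective homomorphism whose kernel $K$ has finite orbits in $\Lambda$, and let $\beta\in\R^d$. Then there are $0\ne\eta\in\Lambda$ and $g_n\in G$, $n\in\Z$, with $\delta(g_n)=n\beta+O(1)$, such that either $g_n\eta=\eta$ for all $n$, or $(g_{qn}\eta)_{n\ge1}$ is dissociated for some $q\in\N$.
\end{lemma}

\begin{proof}
If $\Lambda$ has torsion, pass to the elements killed by a suitable prime. Otherwise pass to $\Lambda\otimes\Q$ and clear denominators at the end. So we may assume that $\Lambda$ is a vector space over a prime field $\Bbbk$.

Choose a simple $K$-submodule $E$. It is finite dimensional, and $K$ acts on it through a finite group. Each $gE$ is a simple $K$-module, and $H=\{\delta(g):gE\cong E\}$ is a subgroup of $\Z^d$. Suppose $\beta\notin\R H$. Take any $g_n$ with $\delta(g_n)=n\beta+O(1)$. For large $q$ the modules $g_{qn}E$ are pairwise non-isomorphic, so their sum is direct, and any non-zero $\eta\in E$ works.

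Suppose $\beta\in\R H$, and let $\Lambda'=\sum_{\delta(g)\in H}gE$. The group $K$ acts on $\Lambda'$ through a finite group. Lift a basis of $H$ to $G$. Suitable powers of the lifts centralize this finite group, and suitable further powers commute on $\Lambda'$. So we may assume that $G=\Z^e$ and that $\delta$ is the identity.

The ring $\Bbbk[\Z^e]$ is Noetherian, so some $\eta\ne0$ has prime annihilator. Let $F$ be the fraction field of the quotient ring, let $c^v\in F^*$ be the image of $v\in\Z^e$, and let $H_0=\{v:c^v=1\}$. If $\beta\in\R H_0$, choose $g_n\in H_0$.

Otherwise we claim that $F$ has an absolute value for which the linear extension of $v\mapsto\log|c^v|$ does not vanish at $\beta$. Given this, for large $q$ the numbers $|c^{g_{qn}}|$ increase or decrease by a factor of at least $3$ at each step, and $(g_{qn}\eta)_n$ is dissociated.

To prove the claim, suppose that all these functionals vanish at $\beta$. Those coming from discrete valuations trivial on $\Bbbk$ have a common kernel $L\ni\beta$, which is a rational subspace. A transcendental element of the finitely generated field $F$ has non-zero value under some such valuation. So $c^v$ is algebraic over $\Bbbk$ for all $v\in L\cap\Z^e$. If $\Bbbk$ is finite, these elements are roots of unity, and $\beta\in\R H_0$. If $\Bbbk=\Q$, they are $S$-units of a number field, whose absolute values all extend to $F$. The logarithmic embedding of the $S$-units has discrete image and finite kernel, so again $\beta\in\R H_0$. This is a contradiction.
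\end{proof}

Let $(W,\mu)$ be a standard probability space and let $\Gamma=(\Gamma_w)_{w\in W}$ be a measurable bundle of countable abelian groups. An \emph{automorphism} $a$ of $\Gamma$ consists of an invertible measure preserving map $w\mapsto aw$ and measurable isomorphisms $\Gamma_w\to\Gamma_{aw}$. A \emph{multisection} is a measurable family of subsets $B_w\subseteq\Gamma_w$ of bounded cardinality.

\begin{proposition}\label{P:bundle}
Let $A$ be a countable abelian group of automorphisms of $\Gamma$, let $T\in A$, and let $(a_N)_N$ be random elements of $A$. Assume the following.
\begin{enumerate}
\item[\rm(T)] There are multisections $\Gamma^{(r)}\uparrow\Gamma$ such that, for every $r$ and both signs,
\[
\lim_{r'\to\infty}\limsup_{N\to\infty}\E\,\mu\{w:a_N^{\pm1}\Gamma^{(r)}_w\not\subseteq\Gamma^{(r')}\}=0 .
\]
\item[\rm(M)] There is $C$ with $\limsup_N\E\,\mu(E\cap a_N^{-1}F)\le C\mu(E)\mu(F)$ for all measurable $E,F$.
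\end{enumerate}
If $\Gamma$ is not trivial almost everywhere, then on some $T$-invariant set of positive measure there is a non-empty multisection $B$ of non-zero elements such that either
\begin{enumerate}[\rm(a)]
\item $B$ is $T$-invariant, or
\item there is $q\in\N$ such that for almost every $w$ in this set some sequence $\gamma_n\in T^{-qn}B_{T^{qn}w}$, $n\ge1$, is dissociated.
\end{enumerate}
\end{proposition}

\begin{proof}
By (M), every $A$-invariant set of positive measure has measure at least $1/C$. So we may assume that $A$ acts ergodically on $W$ and that all fibres are non-trivial. Enumerate the fibres measurably, so that isomorphisms between them become permutations of a fixed countable set.

\smallskip\noindent\emph{Step 1: a limit of the graphs.}
Let $\kappa_N$ be the law of $(w,\,a_Nw,\,a_N|_{\Gamma_w})$, where $w$ has law $\mu$ and is independent of $a_N$. By (T) these laws are tight. Let $\kappa$ be a weak limit point. The first two marginals are always $\mu$, so the convergence persists if we refine the Polish topology of $W$ to make countably many given Borel maps continuous.

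Hence $\kappa$ is carried by triples $(w,w',\phi)$ with $\phi\colon\Gamma_w\to\Gamma_{w'}$ an isomorphism. It is invariant under the diagonal action of $A$, because each $\kappa_N$ is. By (M) its projection to $W\times W$ is at most $C\mu\otimes\mu$.

\smallskip\noindent\emph{Step 2: types.}
Give the total space of $\Gamma$ the product of $\mu$ and counting measure. The group $A$ acts isometrically on $L^1(\Gamma)$. For $\gamma\in\Gamma_w$, let $\tau(\gamma)\in L^1(\Gamma)$ be the density of the law of $\phi\gamma$ under $\kappa$ conditioned on $w$. After discarding an invariant null set,
\[
\tau(a\gamma)=a\tau(\gamma)\quad(a\in A),\qquad \sum_{\gamma\in\Gamma_w}\tau(\gamma)\le C .
\]
All members of a compact set of probability densities have mass at least $1/2$ on one set of finite measure. Therefore
\begin{equation}\label{E:proper}
\sup_w\#\{\gamma\in\Gamma_w:\tau(\gamma)\in\mathcal K\}<\infty\quad\text{for every compact }\mathcal K\subseteq L^1(\Gamma).
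\end{equation}

Consider the condition that the family $(\tau(\phi\gamma))_{\gamma\in\Gamma_w}$ lies in the closure of the diagonal $A$-orbit of $(\tau(\gamma))_{\gamma\in\Gamma_w}$. It is a closed condition, since $A$ acts isometrically. It holds $\kappa_N$-almost surely, and hence $\kappa$-almost surely.

\smallskip\noindent\emph{Step 3: displacements.}
Fix a typical $w_0$ and $0\neq\gamma_0\in\Gamma_{w_0}$. Since $A$ is abelian and isometric, $O=\overline{A\tau(\gamma_0)}$ is a Polish abelian group with origin $\tau(\gamma_0)$. The group $A$ acts on $O$ by a dense set of translations. Let $\Sigma_w=\{\gamma\in\Gamma_w:\tau(\gamma)\in O\}$.

Call an isomorphism $\phi\colon\Gamma_w\to\Gamma_{w'}$ \emph{admissible} if $\phi\Sigma_w=\Sigma_{w'}\ne\emptyset$ and $\tau(\phi\gamma)-\tau(\gamma)$ has the same value $\delta(\phi)\in O$ for all $\gamma\in\Sigma_w$. Admissible maps are closed under inverses and composition, with each other and with $A$, and $\delta$ is additive. By Step 2, the set of $w$ that receive an admissible map from $w_0$ has positive measure. It is $A$-invariant, so it is conull.

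The displacements of the admissible automorphisms of $\Gamma_{w_0}$ form a subgroup $L\le O$. By \eqref{E:proper}, $L$ meets every compact set in a finite set, so it is closed and discrete. The displacements of the admissible maps from $w_0$ to $w$ form a coset of $L$, which depends on $w$ measurably and equivariantly. So $O/L$ carries a probability measure invariant under a dense subgroup. Hence $O/L$ is compact and $O$ is locally compact.

Choose a compact symmetric neighbourhood $\mathcal K$ of $0$ with $\delta(T)\in\mathcal K$ and $\mathcal K+L=O$, and let $O_0$ be the subgroup it generates. By the structure theorem for compactly generated locally compact abelian groups, there is a proper continuous homomorphism $h\colon O_0\to\R^d$ with $h(L\cap O_0)=\Z^d$.

\smallskip\noindent\emph{Step 4: conclusion.}
Let $G$ be the group of admissible automorphisms of $\Gamma_{w_0}$ with displacement in $O_0$, and let $\Lambda$ be the group generated by $\Sigma_{w_0}$. By \eqref{E:proper}, the kernel of $h\delta\colon G\to\Z^d$ has finite orbits in $\Lambda$. Lemma~\ref{L:alg} with $\beta=-h\delta(T)$ gives $\eta$ and $(g_n)_n$. For a large constant $M$, put
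\[
B_w=\{\phi\eta:\ \phi\colon\Gamma_{w_0}\to\Gamma_w\text{ admissible},\ \delta(\phi)\in O_0,\ |h\delta(\phi)|\le M\}.
\]
Since $\eta$ is a fixed combination of elements of $\Sigma_{w_0}$, \eqref{E:proper} shows that $B$ is a multisection.

For almost every $w$ there is an admissible $\phi\colon\Gamma_{w_0}\to\Gamma_w$ with $\delta(\phi)\in\mathcal K$. Then $h\delta(T^n\phi g_n)=O(1)$, so $\phi g_n\eta\in T^{-n}B_{T^nw}$ for all $n\in\Z$. If $(g_{qn}\eta)_n$ is dissociated, this gives (b). If $g_n\eta=\eta$ for all $n$, then $\bigcap_nT^{-n}B_{T^nw}$ is non-empty, and this gives (a).
\end{proof}

\section{Proof of main results}

We prove Theorem~\ref{T:distal} in Subsections~\ref{S:red}--\ref{S:end}, and then deduce Theorems~\ref{T:main} and~\ref{T:rand}.

\subsection{Reductions}\label{S:red}
Put $c(m)=\int\prod_jT^{m_j}f_j\,d\mu$. Fix a free ultrafilter on $\N$, and let $\nu(F)$ be the limit of $\int F\,d\nu_N$ along it. It suffices to show that $\nu(|c|^2)=0$.

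We use induction on $k=|I|$. For $k=2$, $c$ is the Fourier transform of a continuous measure, and the result follows by dominated convergence. So let $k\ge3$, assume the theorem for smaller sets and all ergodic systems, and suppose that $\nu(|c|^2)>0$.

We may assume that $X$ has zero entropy, by the argument of Derrien and Lesigne \cite{DL}. Indeed, by pairwise ergodicity the set where $|m_j-m_{j'}|\le M$ has $\nu$-mean zero for every $M$ and $j\neq j'$. After an approximation, all $f_j$ are measurable with respect to one $\mathcal F$ as in (B4). For each ordering of the $m_j$, replace $f_j$ by $\E(f_j|\Pi)$ in increasing order of $m_j$. By reverse martingale convergence, the errors tend to $0$ as the gaps grow.

Subtracting $m_s$ from all coordinates, we may also assume that $m_s=0$. Fix $t\in I\setminus\{s\}$ and put $I_1=\{s\}$, $I_2=\{t\}$ and $I_0=I\setminus\{s,t\}$.

\subsection{Iterated limits}
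Let $\alpha$ be a countable ordinal. We use an ordered set of \emph{axes}: first the \emph{internal} axes $\iota<\alpha$, and after them the \emph{external} axes $1,2,3,\ldots$. Each axis $i$ carries a variable $m^{(i)}\in\Z^I$.

Consider the bounded $L^\infty(\mu)$-valued functions $F$ of finitely many of these variables. Define $\E F$ by integrating over $X$ and then applying $\nu$ to each variable, starting with the last axis. This is a positive normalized functional on a commutative $*$-algebra. Its completion is $L^\infty(\Omega)$ for a probability space $\Omega=\Omega(\alpha)$, in general not separable. Order preserving injections of sets of axes induce measure preserving embeddings.

The transformation $T$ acts on the values of $F$. For $u\in\Z^I$, let $S_i^u$ act by $T^{u\cdot m^{(i)}}$. We identify $j\in I$ with the $j$-th basis vector, so that $S_i^s$ is the identity. For a finitely supported family $v=(v_i)_i$ in $\Z^I$, put $S^v=\prod_iS_i^{v_i}$. All these maps commute and preserve $\E$. We use the following $\sigma$-algebras.
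\begin{itemize}
\item $\cX$ consists of the functions that depend on no variable.
\item $\mathbf D$ is generated by the functions with values in $L^\infty(\cD)$, and $\cJ\subseteq\mathbf D$ by the scalar valued functions. Conditional expectations on $\mathbf D$ and $\cJ$ are computed value by value.
\item $\cY_l$ is generated by the $S^v\cX$ with $v$ supported on the internal axes and the external axes below $l$. We write $\cY=\cY_1$ and $\cY_\infty=\bigvee_l\cY_l$.
\item $\cH_i^u$ is generated by the $S^v\cX$ with $v_i=u$.
\item $\cO(l,n,J)=\bigvee_{j\in J}S_n^j\cY_l$, for external axes $l\le n$ and $J\subsetneq I$, possibly empty.
\end{itemize}

A \emph{scheme} is a sequence $(R_\iota)_{\iota<\alpha}$ of finite subsets of $\Z^I$. Its \emph{parameter} is
\[
\cP=\mathbf D\vee\bigvee_{\iota<\alpha}\ \bigvee_{u\in R_\iota}\cH_\iota^u .
\]
It is invariant under $T$ and under $S_n^u$ for external $n$. The scheme is \emph{good} if:
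\begin{enumerate}[(G1)]
\item for every external $n$ and $J\subsetneq I$, the $\sigma$-algebras $S_n^j\cY_n$, $j\in J$, are independent given $\cP$;
\item $\E(g|\cP)=\E(g|\cD)$ for all $g\in L^\infty(\cX)$.
\end{enumerate}

An \emph{extension} of a scheme is a longer sequence beginning with it. It comes with an embedding $\pi\colon L^2(\Omega(\alpha))\to L^2(\Omega(\alpha'))$ that keeps the internal axes and sends external axis $n$ to external axis $n$. Primes denote the objects of the extension. The map $\pi$ sends $\cP\vee\cO(l,n,J)$ into $\cP'\vee\cO'(l,n,J)$.

\begin{lemma}\label{L:sat}
There is a good scheme such that, for every good extension, every $F\in L^2(\cY_\infty)$ and all $l,n,J$,
\begin{equation}\label{E:sat}
\E\big(\pi F\,|\,\cP'\vee\cO'(l,n,J)\big)=\pi\,\E\big(F\,|\,\cP\vee\cO(l,n,J)\big).
\end{equation}
\end{lemma}

\begin{proof}
The empty scheme is good. Indeed, (G2) is clear. For (G1), let $J\subsetneq I$ and $F_j\in L^\infty(\mu)$, $j\in J$, with $\E(F_j|\cD)=0$ for some $j$. The inductive hypothesis for $X\times_\cD X$ and the functions $F_j\otimes\bar F_j$ gives
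\[
\nu\Big(\Big\|\E\Big(\prod_{j\in J}T^{m_j}F_j\,\Big|\,\cD\Big)\Big\|_2^2\Big)=0 .
\]
Apply this on axis $n$, with the earlier variables fixed.

The union of an increasing sequence of good schemes is good, by martingale convergence, since the images of the parameters increase to the parameter of the union.

The norm $\|\E(F|\cP\vee\cO(l,n,J))\|_2$ is bounded and does not decrease under extensions. Build an increasing sequence of good schemes as follows. At each stage choose a countable dense subset of $L^2(\cY_\infty)$. Schedule every pair consisting of such an $F$ and a choice of $(l,n,J)$ to be treated infinitely often. At step $r$, pass to a good extension that brings the scheduled norm within $2^{-r}$ of its supremum over all good extensions.

No good extension of the union increases any of these norms. The chosen functions are dense in $L^2(\cY_\infty)$ for the union, so the same holds for all $F$. Equality of norms for nested projections gives \eqref{E:sat}.
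\end{proof}

Fix such a scheme from now on. The separable $\sigma$-algebra $\cY$ is generated by a random variable $y$ with values in a standard system $Y$ of zero entropy. For an external axis $i$, let $\lambda_i$ be the conditional law given $\cP$ of the three variables $(S_i^jy)_{j\in I_b}$, $b=0,1,2$. By (G1) they form a triple.

\begin{lemma}\label{L:sq}
For external axes $i<n$, the array $Y_{ab}=(S_i^{j}S_n^{j'}y)_{j\in I_a,\,j'\in I_b}$ is almost surely a square under its conditional law given $\cP$. The sequence $(\lambda_i)_i$ is spreadable, and the shift of the external axes sends $\lambda_i$ to $\lambda_{i+1}$.
\end{lemma}

\begin{proof}
Write $\cH^j=\cH_1^j$ and $\cH^R=\bigvee_{j\in R}\cH^j$. For $\cO=\cO(l,n,J)$ with $l\ge2$, let $\cO^j$ be generated by those generators $S^v\cX$ of $\cO$ that have $v_1=j$, and let $\cO^R=\bigvee_{j\in R}\cO^j$. We claim that for $R\subseteq I$ with $|R|\le k-2$ and $j\in I\setminus R$,
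\begin{equation}\label{E:scr}
\cH^j\ \text{ is independent of }\ \cH^R\vee\cO\ \text{ given }\ \cP\vee\cO^j .
\end{equation}

Consider the extension that makes external axis $1$ internal, with the set $\{r-j:r\in R\}$. It lives on the same space $\Omega$. Its parameter is $S_1^{-j}(\cP\vee\cH^R)$, and $\pi$ is the shift of the external axes, so $\pi\cY_\infty=\cH_1^0$. If this extension is good, then \eqref{E:sat}, translated by $S_1^j$, gives \eqref{E:scr}.

We prove that it is good by induction on $|R|$. For $R=\emptyset$ there is nothing to check. In general, apply \eqref{E:scr} with smaller sets to the elements of $R$, one after another. The conditional law of $\cH^R$ given $\cP\vee\cO$ then depends only on $\cP\vee\cO^R$. Since $\cO^R\subseteq\cH^R$, this means that
\begin{equation}\label{E:scr2}
\E(F|\cP\vee\cH^R)=\E(F|\cP\vee\cO^R)\qquad\text{for }F\in L^\infty(\cO).
\end{equation}

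Take $l=n$. The $\sigma$-algebras $S_n^{j'}\cY_n$, $j'\in J$, are independent given $\cP$, and $\cO^R$ is the join of one subalgebra of each. So they are independent given $\cP\vee\cO^R$, and by \eqref{E:scr2} also given $\cP\vee\cH^R$. This is (G1) for the extension.

Next take $l=n=2$ and $J=\{s\}$. For $g\in L^\infty(\cX)$, \eqref{E:scr2} gives
\[
\E(S_1^jg\,|\,\cP\vee\cH^R)=\E\Big(S_1^jg\,\Big|\,\cP\vee\bigvee_{r\in R}S_1^r\cY\Big)=S_1^j\E(g|\cD).
\]
The second equality uses (G1) for the proper subset $R\cup\{j\}$, and (G2). This is (G2) for the extension, and the claim is proved.

Let $i=1$. The columns satisfy (S1) by (G1), and the rows by \eqref{E:scr} with $J=\emptyset$. Property (S2) follows from \eqref{E:scr} with $l=2$, applied to the elements of $I_a$ one after another. The sets $R$ that occur have at most $|I_a\cup I_{a'}|-1\le k-2$ elements.

By \eqref{E:sat} for $R=J=\emptyset$, the shift of the external axes commutes with $\E(\cdot|\cP)$ on $L^2(\cY_\infty)$. This gives the case of general $i$ and the last assertion.

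Finally, let $\pi$ come from an increasing map of the external axes that fixes axis $1$, and let $F\in L^2(\cY_2)$. Then $\pi\E(F|\cP)=\E(F|\pi\cP)$ has the same norm as $\E(F|\cP)$, and $\pi\cP\subseteq\cP$, so the two are equal. Thus $\pi$ fixes $\lambda_1$. Together with the statement about shifts, this shows that every increasing map $\pi$ sends $\lambda_i$ to $\lambda_{\pi(i)}$.
\end{proof}

\subsection{The labels}
Choose a separable $\sigma$-algebra $\cW$ with $\cD\subseteq\cW\subseteq\cP$ that contains $\E(F|\cP)$ for all $F\in L^2(\cY_\infty)$, and is stable under $T$, the external $S_i^u$ and $\E(\cdot|\cJ)$. Realize $\cW$ on a standard probability space $W$. Let $\eta_w$ be the conditional law of $y$ at $w\in W$, and abbreviate $S_i=S_i^t$.

Let $\Gamma_{i,w}\subseteq L^2(\eta_w)$ be the group of labels of the triple $\lambda_i(w)$ at its entry $y$. The entry $S_iy$ has law $\eta_{S_iw}$. Taking partners therefore defines an injective homomorphism $V_i$ from $\Gamma_{i,w}$ to the unimodular functions in $L^2(\eta_{S_iw})$, modulo constants. The transformation $T$ maps $\Gamma_{i,w}$ onto $\Gamma_{i,Tw}$ and commutes with $V_i$.

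Let $(\varphi_l)_l$ be the indicators of a countable generating algebra of $Y$. We use the following observation twice. If the subspaces $N_i\subseteq L^2(\eta_w)$ are pairwise orthogonal and the pairs $(\eta_w,N_i)$ are identically distributed, then $N_i=0$ almost surely. This follows from Bessel's inequality applied to each $\varphi_l$.

\begin{lemma}\label{L:freq}
The following hold almost surely.
\begin{enumerate}[\rm(i)]
\item The active space of $\lambda_i$ at $y$ is spanned by $\Gamma_{i,w}$.
\item Distinct elements of $\Gamma_w:=\bigcup_i\Gamma_{i,w}$ are orthogonal.
\item Each element of $\Gamma_w$ lies in $\Gamma_{i,w}$ for a set of $i$ that has a positive density.
\end{enumerate}
Moreover, with positive probability some $\chi\in\Gamma_w$ has $\langle f_s,\chi\rangle_{L^2(\eta_w)}\ne0$.
\end{lemma}

\begin{proof}
Let $N_i$ be the orthogonal complement of $\Gamma_{i,w}$ in the active space. By Lemma~\ref{L:sq} and Proposition~\ref{P:sq}(i), the $N_i$ are pairwise orthogonal, so they vanish. This is (i). Then (ii) follows from Proposition~\ref{P:sq}(ii).

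For (iii), condition so that the $\lambda_i$ become i.i.d., and let $p(\chi)$ be the conditional probability that $\chi$ is a label. Let $N_i$ now be the span of those $\chi\in\Gamma_{i,w}$ with $p(\chi)=0$. Such a $\chi$ almost surely lies in no other $\Gamma_{n,w}$, so by (ii) the $N_i$ are pairwise orthogonal and vanish. The law of large numbers gives (iii).

The function $\bar c(m^{(1)})$ is $\cP$-measurable, and $\E\big(\bar c(m^{(1)})\prod_jS_1^jf_j\big)=\nu(|c|^2)>0$. So with positive probability $f_s$ is not orthogonal to the active space of $\lambda_1$, and (i) gives the last assertion.
\end{proof}

The \emph{level} of a unit vector $\chi\in L^2(\eta_w)$ is the least $r$ such that $|\langle\chi,\varphi_l\rangle|\ge1/r$ for some $l\le r$. An orthonormal family has at most $r^3$ members of level at most $r$. Let $E_i(r,r')$ be the event that $V_i$ matches two labels of $\lambda_i$, one of level at most $r$ and the other of level greater than $r'$. It depends only on $\lambda_i$, and it decreases to a null set as $r'\to\infty$.

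Disintegrate the measure on $W$ over $\cW\cap\cJ$, with conditional measures $\mu_\theta$. They are invariant under $T$ and all $S_i$. By the law of large numbers, for almost every $\theta$ and all $r$,
\begin{equation}\label{E:T}
\lim_{r'\to\infty}\lim_{N\to\infty}\frac1N\sum_{i\le N}\mu_\theta(E_i(r,r'))=0 .
\end{equation}

Next let $P$ be the conditional expectation on the $T^Q$-invariant sets of $X$, applied value by value. If $F$ depends on finitely many axes, then by pairwise ergodicity and the spectral theorem the functions $S_i(F-PF)$ are pairwise orthogonal for large $i$. Hence $\frac1N\sum_{i\le N}S_i(F-PF)\to0$ for all $F\in L^2(\Omega)$. Since $X$ is ergodic, $0\le PF\le Q\,\E(F|\cJ)$ when $F\ge0$. By a diagonal argument over a countable generating algebra of $W$, there is a subsequence of $N$ along which, for almost every $\theta$ and all measurable $E,F\subseteq W$,
\begin{equation}\label{E:M}
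\limsup_{N}\frac1N\sum_{i\le N}\mu_\theta(E\cap S_i^{-1}F)\le Q\,\mu_\theta(E)\mu_\theta(F).
\end{equation}
All limits in $N$ in the next two subsections are taken along this subsequence.

\subsection{Making the maps $V_i$ everywhere defined}
The \emph{pattern} of $\chi\in\Gamma_w$ is the sequence whose $i$-th entry records whether $\chi$ is in the domain of $V_i$ and whether it is in the range of $V_i$.

By Proposition~\ref{P:sq}(iii), applied at each of the four corners, $V_i$ does not change the entries other than the $i$-th. In particular, by Lemma~\ref{L:freq}(iii), it takes values in $\Gamma$. Also $V_iV_n\chi=V_nV_i\chi$ whenever $\chi$ lies in both domains. Clearly $T$ preserves patterns.

\begin{lemma}\label{L:pat}
For almost every $\theta$ there is a countable set that contains the patterns of all elements of $\Gamma_w$, for $\mu_\theta$-almost every $w$. Moreover, $V_i$ preserves patterns almost surely.
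\end{lemma}

\begin{proof}
Let $\chi_w\in\Gamma_w$ be a measurable section of level at most $r$ over a set $E$, and suppose that the law of its pattern has no atoms. Let $p(\chi_w)>0$ be the density in Lemma~\ref{L:freq}(iii). Let $Z_l$ be the set of $(w,w')\in E\times W$ such that the pattern of $\chi_w$ agrees in its first $l$ entries with the pattern of some element of $\Gamma_{w'}$ of level at most $r'$. It is a finite union of rectangles.

If $i>l$, $\chi_w\in\Gamma_{i,w}$ and $w\notin E_i(r,r')$, then $(w,S_iw)\in Z_l$. So \eqref{E:T} and \eqref{E:M} give
\[
\int_Ep(\chi_w)\,d\mu_\theta\le\varepsilon(r')+Q\,(\mu_\theta\otimes\mu_\theta)(Z_l),
\]
where $\varepsilon(r')\to0$ as $r'\to\infty$. The last term tends to $0$ as $l\to\infty$, since there are no atoms. Hence $\mu_\theta(E)=0$, which proves the first assertion.

Let $E_i'$ be the event that $V_i$ changes the $i$-th entry of the pattern of some label of level at most $r$. Given $r'\ge r$ and $\varepsilon>0$, there is a finite set of patterns that, outside a set of $\mu_\theta$-measure $\varepsilon$, contains those of all labels of level at most $r'$. For large $i$, no two of its elements differ only in the $i$-th entry. So
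\[
\mu_\theta(E_i')\le2\varepsilon+\mu_\theta(E_i(r,r'))
\]
for large $i$, and by \eqref{E:T} the averages of $\mu_\theta(E_i')$ tend to $0$. But $E_i'$ is determined by $\lambda_i$ and its translates under $S_i^{\pm1}$, so by Lemma~\ref{L:sq} its unconditional probability does not depend on $i$. Therefore that probability is $0$.
\end{proof}

In particular, $V_i$ has the same domain and range.

\subsection{End of the proof of Theorem~\ref{T:distal}}\label{S:end}
By Lemmas~\ref{L:freq} and~\ref{L:pat}, we can fix a typical $\theta$ and a set $D\subseteq\N$ of positive density such that the bundle of groups
\[
\Gamma^*_w=\bigcap_{i\in D}\Gamma_{i,w}
\]
contains, with positive $\mu_\theta$-probability, a label not orthogonal to $f_s$. The maps $T$ and $V_i$, $i\in D$, generate an abelian group $A$ of automorphisms of $\Gamma^*$. Let $a_N=V_i$, with $i$ uniform in $D\cap[1,N]$. Then \eqref{E:T} and \eqref{E:M} give (T) and (M) for $\Gamma^*$, and so for its quotients by $A$-invariant subbundles.

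We work in the system $W\times Y$ with the measure $\int\delta_w\otimes\eta_w\,d\mu_\theta(w)$. As $\theta$ is typical, $X$ is a factor of this system, $\E(g|\cW)=\E(g|\cD)$ for $g\in L^\infty(\cX)$, and the entropy relative to $\cW$ is zero.

Consider the $A$-invariant subbundles $\Gamma'\subseteq\Gamma^*$ such that the factor $\cW'$ generated by $\cW$ and the labels of $\Gamma'$ satisfies $\E(g|\cW')=\E(g|\cD)$ for all $g\in L^\infty(\cX)$. The trivial subbundle is one of them, and the property passes to increasing unions. So there is a maximal one, $\Gamma'$. Since $\E(f_s|\cW')=0$, we have $\Gamma'\neq\Gamma^*$. Apply Proposition~\ref{P:bundle} to $\Gamma^*/\Gamma'$.

In case (a), $T$ permutes the labels representing $B$, up to $\cW'$-measurable unimodular factors. The same holds for every $A$-translate of $B$. So together these labels generate a compact extension of $\cW'$. By (B3), this contradicts the maximality of $\Gamma'$.

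In case (b), choose finitely many unimodular functions on $W\times Y$ whose restrictions to the fibres represent the elements of $B$. Let $\xi$ be the finite partition that records the quadrant in which each of them lies. For $w$ in a set of positive measure we get functions $\chi_n$, each of which is one of the chosen functions composed with $T^{qn}$. Every non-trivial product of them with exponents in $\{0,\pm1\}$ is a non-trivial label, and so has $\eta_w$-mean zero. Hence
\[
\int\prod_{n=1}^N\big(1+\operatorname{Re}(\bar z_n\chi_n)\big)\,d\eta_w=1\qquad\text{whenever }|z_n|=1 .
\]
The integrand is non-negative. On a given atom of $\bigvee_{n\le N}T^{-qn}\xi$, a suitable choice of the $z_n$ makes it at least $(3/2)^N$. So every atom has $\eta_w$-measure at most $(2/3)^N$, and the entropy relative to $\cW$ is positive. This contradiction proves Theorem~\ref{T:distal}.\qed

\subsection{From the distal factor to the nilfactor}

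\begin{proof}[Proof of Theorem~\ref{T:main}]
By ergodic decomposition we may assume that $X$ is ergodic. For $\mathbf f=(f_1,\ldots,f_\ell)$, write $A_N(\mathbf f)$ for \eqref{E:av}.

On an $\ell$-step nilsystem with continuous $f_j$, the hypothesis applied to $(b,b^2,\ldots,b^\ell)$ gives $A_N(\mathbf f)\to A(\mathbf f)$ pointwise. By approximation, this convergence holds in $L^2(\mu)$ for all $\cZ_\ell$-measurable $f_j$. By \eqref{E:HK}, it remains to show that $\|A_N(\mathbf f)\|_2\to0$ when some $f_j$ is orthogonal to $\cZ_\ell$.

Let $I$ consist of two copies of $\{1,\ldots,\ell\}$. Let $\nu_N$ be the law of $((ja(n))_j,(ja(n'))_j)$, with $n,n'$ independent and uniform in $[1,N]$. The hypothesis for circle rotations shows that $(\nu_N)_N$ is pairwise ergodic with $Q=\ell!$. By Theorem~\ref{T:distal}, $\|A_N(\mathbf f)\|_2^2\to0$ if some $f_j$ is orthogonal to $\cD$. So we may assume that $X$ is distal.

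Fix a free ultrafilter, and define joinings $\lambda$ and $\lambda^0$ on $X^I$ by
\[
\int\bigotimes_jf_j\otimes\bigotimes_jg_j\,d\lambda=\lim_N\int A_N(\mathbf f)A_N(\mathbf g)\,d\mu,\qquad
\int\bigotimes_jf_j\otimes\bigotimes_jg_j\,d\lambda^0=\int A(\mathbf f)A(\mathbf g)\,d\mu .
\]
Both are invariant under the diagonal action of $T$, and they agree on $\cZ_\ell^I$. It suffices to prove that $\lambda=\lambda^0$.

Let $F=\bigotimes_{j\in I}F_j$ with $|F_j|\le1$, and suppose that $\E(F_j|\cZ_\ell)=0$ for one $j$. By \eqref{E:HK}, $\int F\,d\lambda^0=0$. So $\lambda^0$ is relatively independent over $\cY^I$ for every factor $\cY\supseteq\cZ_\ell$. Moreover,
\[
\lim_{H\to\infty}\Big|\frac1H\sum_{h\le H}\int\bar F\cdot T^hF\,d\lambda^0\Big|\le C_\ell\limsup_{H\to\infty}\frac1H\sum_{h\le H}\nnorm{\bar F_j\,T^hF_j}_\ell\le C_\ell\nnorm{F_j}_{\ell+1}^2=0 .
\]
Hence such an $F$ is orthogonal in $L^2(\lambda^0)$ to all invariant functions.

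We now climb the tower in (B1). Equality of the two joinings passes to inverse limits. Suppose that they agree on $\cY^I$, where $\cY\supseteq\cZ_\ell$, and let $\cY'\to\cY$ be isometric. Let $\Phi=\bigotimes_{j\in I}\varphi_j$, where each $\varphi_j$ is either $1$ or a vector function as in (B2), and not all are $1$. We must show that $u=\E_\lambda(\Phi|\cY^I)$ vanishes.

The vectors $\Phi$ and $u$ are multiplied by the same unitary matrix under $T$. So $\Psi=\langle\Phi,u\rangle$ is an invariant function in $L^2(\lambda^0)$. It also lies in the span of product functions with one factor orthogonal to $\cY$. By the previous paragraph, $\Psi=0$. Relative independence gives $\E_{\lambda^0}(|\Psi|^2\,|\,\cY^I)=|u|^2$, so $u=0$. Thus the joinings agree on $(\cY')^I$, and the proof is complete.
\end{proof}

\subsection{Random sequences}

\begin{proof}[Proof of Theorem~\ref{T:rand}]
By Theorem~\ref{T:main}, it suffices to show that $(b(r_n))_n$ is almost surely nil-equidistributed. This is a standard net argument (compare \cite{FLW2}).

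Every nilsystem embeds in one on a nilmanifold $G/\Gamma$ with $G$ connected and simply connected \cite{L}. Up to isomorphism there are countably many such nilmanifolds. So we may fix $G/\Gamma$, a Lipschitz function $F$ with $|F|\le1$, a compact set $\mathcal K\subseteq G$ and $\varepsilon>0$, and consider the sequences
\[
\psi(n)=F(g^{b(n)}x\Gamma),\qquad g,x\in\mathcal K .
\]
In exponential coordinates $g^mx$ is a polynomial in $(g,x,m)$, and $b$ has polynomial growth. So the restrictions of these sequences to $[1,N]$ have an $\varepsilon$-net in the supremum norm with $N^{O(1)}$ elements.

Let $\xi_n$ be the indicator that $n$ is selected, and let $M_N=\sum_{n\le N}\sigma_n$, so that $M_N/\log N\to\infty$. For a fixed $\psi$, Bernstein's inequality gives
\[
\mathbb P\Big(\Big|\sum_{n\le N}(\xi_n-\sigma_n)\psi(n)\Big|>\varepsilon M_N\Big)\le4e^{-c\varepsilon^2M_N}.
\]
Take a union bound over the net and apply the Borel--Cantelli lemma. Almost surely $\sum_{n\le N}\xi_n\sim M_N$ and $\sum_{n\le N}(\xi_n-\sigma_n)\psi(n)=o(M_N)$ for all $\psi$ at once. Since $(\sigma_n)_n$ is non-increasing, partial summation shows that $M_N^{-1}\sum_{n\le N}\sigma_n\psi(n)$ converges to the Ces\`aro limit of $\psi$. By the assumption on $b$, this is the Ces\`aro limit of $F(g^nx\Gamma)$.
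\end{proof}

\end{document}
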